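\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\wR}{\widetilde R}
\newcommand{\Lul}{L^2_{\mathrm{ul}}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{informaltheorem}{Theorem}
\theoremstyle{definition}
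\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\title{Dynamical Rigidity of Stratified Shear Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which solutions of the inviscid two-dimensional Boussinesq equations on $\T\times\R$ can remain close, in the Lipschitz norm, to a uniformly monotone and stably stratified shear flow. The only ones that stay close for all positive and negative times are stratified shear flows. Under the Miles--Howard condition, positive times suffice: every perturbation whose horizontal derivative has size $\mathfrak d>0$, however small and smooth, leaves a fixed Lipschitz neighbourhood in time $O(\mathfrak d^{-2-\delta})$, and the exponent $2$ is optimal. We assume no regularity beyond Lipschitz, no decay and no genericity. The proof combines a regularity theory along particle trajectories with a nonlinear, time-dependent form of the Miles--Howard identity. In the periodic channel, we show that stratified Couette flow is rigid for Richardson numbers below $1/4$ and flexible above $1/4$.
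\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the inviscid Boussinesq system on the cylinder $M:=\T\times\R$,
\begin{equation}\label{eq:B}
\begin{cases}
\pa_t\bu+\bu\cdot\nabla\bu+\nabla p=-\rho e_2,\\
\pa_t\rho+\bu\cdot\nabla\rho=0,\\
\nabla\cdot\bu=0,
\end{cases}
\end{equation}
for a velocity $\bu=(u,v)$, a density $\rho$ and a pressure $p$, all periodic in $x$. Its basic equilibria are the stratified shear flows $\bu=(U(y),0)$, $\rho=\bar\rho(y)$. The shear rate, the buoyancy frequency and the Richardson number of such a flow are given by
\[
\gamma:=U',\qquad N^2:=-\bar\rho\,',\qquad \cJ:=N^2/\gamma^2 .
\]
We study flows that are uniformly monotone and stably stratified, in the following sense:
\begin{equation}\label{H}\tag{H}
\gamma\text{ and }N^2\text{ are bounded Lipschitz functions on $\R$ with positive infimum.}
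\end{equation}
The model case is the stratified Couette flow $U=y$, $\bar\rho=-\cJ y$.

Nualart, Park and Pe\~nafiel-Tom\'as \cite{NPP} recently found that stratification makes stagnation very restrictive. In the periodic channel, smooth steady states that are $C^2$ close to a shear flow with simple, stably stratified, interior stagnation lines are themselves shear flows \cite[Theorem 3]{NPP}. Steady states matter because they are candidates for the long-time behaviour, so behind this result lies a question about the evolution.

\begin{question}
\textit{Which solutions of \eqref{eq:B} can stay close to a stably stratified shear flow, and for how long?}
\end{question}

The Miles--Howard theorem \cite{Miles,Howard} excludes growing modes when $\cJ\ge\frac14$. Even so, in the linearization at Couette flow with $\cJ>\frac14$ the vorticity and the density gradient grow like $t^{1/2}$ \cite{Hartman,BCD}. Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD} proved that this growth occurs in the nonlinear problem, for Gevrey perturbations of Couette flow of size $\ep$ whose $x$-dependent part is not too small, up to a small multiple of the time $\ep^{-2}$. Their result leaves open whether other perturbations can stay close forever, for instance by organizing into waves or through a chain of echoes.

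\subsection{Main results}
We measure proximity in the Lipschitz norm, which is the norm that controls the local Richardson number.

\begin{definition}\label{def:close}
A distributional solution of \eqref{eq:B} is \emph{$\ep$-close} on a time interval $I$ if $\int_\T v\dd x=0$ and
\[
\mathcal N(t):=\|\bu(t)-(U,0)\|_{W^{1,\infty}(M)}+\|\rho(t)-\bar\rho\|_{W^{1,\infty}(M)}\le\ep\qquad\text{for }t\in I .
\]
\end{definition}

The condition on $v$ only removes a rigid vertical motion. Such solutions are continuous in time (see Section~\ref{sec:lag}). Since no decay is required, we use the norm $\|f\|_{\Lul}:=\sup_{y_0}\|f\|_{L^2(\T\times[y_0,y_0+1])}$.

\subsubsection{\textbf{Rigidity and damping for every positive Richardson number}}
The first result needs no spectral assumption.

\begin{informaltheorem}[\textbf{=Theorem~\ref{thm:liouville}}]\label{inf:1}
Assume \eqref{H}. There is $\ep_0>0$ such that every solution that is $\ep_0$-close for all $t\in\R$ is a stratified shear flow. Every solution that is $\ep_0$-close for all $t\ge0$ converges uniformly to a stratified shear flow, and $\|\pa_x(\bu,\rho)(t)\|_{\Lul}$ decays at an algebraic rate.
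\end{informaltheorem}

In particular, a Lipschitz neighbourhood of the shear flow contains no steady, travelling, time-periodic or quasi-periodic solution that depends on $x$.

\subsubsection{\textbf{Every perturbation of a Miles--Howard flow escapes}}
Our main result gives a one-sided and quantitative conclusion in the spectrally stable regime.

\begin{informaltheorem}[\textbf{=Theorem~\ref{thm:escape}}]\label{inf:2}
Assume \eqref{H} and $\inf\cJ>\frac14$. For each $\delta>0$ there are $\ep_0,C>0$ such that every solution that is $\ep$-close on $[0,T]$, with $\ep\le\ep_0$, satisfies
\[
\sup_{0\le t\le T}\|\pa_x(\bu,\rho)(t)\|_{\Lul}\le C\ep\,(1+T)^{-\frac12+\delta}.
\]
\end{informaltheorem}

The estimate includes the initial time. Therefore, if $\mathfrak d:=\|\pa_x(\bu,\rho)(0)\|_{\Lul}$, then
\begin{equation}\label{eq:growth}
\sup_{0\le t\le T}\mathcal N(t)\ \ge\ \min\big\{\ep_0,\ C^{-1}\mathfrak d\,(1+T)^{\frac12-\delta}\big\}.
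\end{equation}
Every initial datum that is not a shear flow thus leaves a fixed Lipschitz neighbourhood, and it does so at essentially the linear rate or faster. So each flow in Theorem~\ref{inf:2} is nonlinearly unstable in $W^{1,\infty}$, no matter how strong the norm in which the perturbation is initially small, and there is no exceptional set of $x$-dependent data.

\begin{example}\label{ex:kelvin}
Let $\cJ\ge0$ be a constant and let $\big((1+t^2)\xi'\big)'+\cJ\xi=0$. The classical sheared plane wave
\[
\bu=(y,0)+\xi'(t)\cos(x-ty)\,(t,1),\qquad \rho=-\cJ y+\cJ\xi(t)\cos(x-ty)
\]
solves \eqref{eq:B} exactly. If $\cJ>\frac14$, then $\mathcal N(t)\lesssim\mathfrak d\,(1+t)^{1/2}$, so the exponent $\frac12$ in Theorem~\ref{inf:2} is optimal. If $\cJ=0$, then $\mathcal N(t)\lesssim\mathfrak d$ for all $t\in\R$, so both theorems fail without stratification.
\end{example}

\begin{remark}
The topology is sharp as well. As in \cite{DN} and \cite[Remark 1.5]{NPP}, one can make $U$ and $\bar\rho$ constant in a thin strip and place a compactly supported radial vortex inside it. This gives travelling waves whose difference from the shear flow is bounded in $W^{1,\infty}$ and arbitrarily small in $W^{1,q}\cap C^s$, for any $q<\infty$ and $s<1$.
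\end{remark}

\begin{remark}
It is expected in \cite{BBCD} that the growth eventually overturns the density. We do not prove this: the constant $\ep_0$ in \eqref{eq:growth} is independent of the perturbation, but it is small. We also do not know whether the loss $\delta$ can be removed.
\end{remark}

We now describe the proofs. A Lipschitz bound gives no compactness for gradients, and it allows the flow map to drift by $\ep t$ from that of the shear. Hence the solution cannot be compared with a linear one over long times. We work instead with the oscillation of the vorticity and of $\pa_y\rho$ along each particle trajectory. Their material derivatives are essentially $\pa_x\rho$ and $\pa_xu$, so this oscillation measures the distance to the set of shear flows.

On a time window of any length we relabel the particles at the centre of the window. After rescaling time, the nonlinear terms have relative size $\ep$, uniformly in the length. An iteration over time scales, in the spirit of Campanato \cite{Campanato}, then shows that the oscillation on short windows is much smaller than on a long window around them. This proves Theorem~\ref{inf:1}.

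That estimate uses both the past and the future. To dispense with the past, we integrate the Jacobian of the half-order time derivatives of the horizontal velocity and of the height of the particles. To leading order, this Jacobian is the time derivative of a quadratic form that is definite exactly when $\cJ>\frac14$. The idea is a time-dependent version of Howard's substitution by $(U-c)^{1/2}$ \cite{Howard}, and the form plays the role of the wave action \cite{AM}. Each dyadic time scale contributes a cubic error. An $L^2$ estimate just fails to sum these errors, which is why we prove the regularity estimate in $L^3$ too.

\subsubsection{\textbf{Rigidity and flexibility in the periodic channel}}
On the cylinder every wave speed has a critical layer. Walls allow waves without one, and then the answer changes at the Miles--Howard value.

\begin{informaltheorem}[\textbf{=Theorem~\ref{thm:channel}}]\label{inf:3}
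Consider stratified Couette flow in $\T\times[-1,1]$. If $0<\cJ<\frac14$, every classical solution that stays sufficiently $C^1$ close to it for all $t\in\R$ is a stratified shear flow. If $\cJ>\frac14$, there are $x$-dependent travelling waves arbitrarily close to it in any $C^k$.
\end{informaltheorem}

Thus Theorem~\ref{inf:2} is false in the channel. The proof of Theorem~\ref{inf:3} is short and independent of the rest of the paper.

\subsection{Related works}
The absorption of internal waves at critical layers was described in \cite{BB}. Linear inviscid damping for \eqref{eq:B} was proved in \cite{YL} for Couette flow, in \cite{BCD} for nearby shear flows, and in \cite{CZN,EN} in the channel. The neutral modes from which the waves of Theorem~\ref{inf:3} bifurcate are well known; see \cite{YL,CZN}. At the nonlinear level, the closest results are \cite{BBCD} for the evolution and \cite{NPP} for steady states. Unlike \cite{BBCD}, we give no lower bound on the time for which a solution stays close.

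Other mechanisms of growth in stratified fluids rely on symmetry and sign conditions \cite{KPY}, on unstable spectrum \cite{LWZ,BFM}, or on critical regularity \cite{BMZ}. For the long-time stability of the rest state, see \cite{JW}.

Homogeneous fluids behave differently. Small Gevrey perturbations of stable monotone shear flows keep a small vorticity perturbation forever \cite{BM,IJ,MZ}, and at low regularity there are steady states and travelling waves near Couette flow \cite{LZ,GLQ}. Damping for rough vorticity in unbounded domains was recently obtained from monotonicity formulas in \cite{GL}. The twisting of the flow map produces instability in norms above the Lipschitz norm \cite{Koch,DEJ}.

\subsection*{Organization of the paper}
Section~\ref{sec:lag} derives the equations along trajectories. Section~\ref{sec:reg} contains the regularity estimate and the proof of Theorem~\ref{inf:1}. The wave action estimate and Theorem~\ref{inf:2} are proved in Section~\ref{sec:action}, and Section~\ref{sec:channel} treats the channel (Theorem~\ref{inf:3}). Appendix~\ref{app} constructs the test functions used in Section~\ref{sec:reg}.

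\section{Reformulation along particle trajectories}\label{sec:lag}

In Sections~\ref{sec:lag}--\ref{sec:action} we assume \eqref{H} and consider an $\ep$-close solution with $\ep$ small. We fix exponents
\begin{equation}\label{eq:exponents}
0<\beta<\alpha<\tfrac12-\nu,\qquad \nu:=\big(\tfrac14-\inf\cJ\big)_+^{1/2}<\tfrac12 .
\end{equation}
Implicit constants may depend on the shear flow, on $\alpha,\beta$ and on fixed test functions. A prime on a quantity attached to the fluid denotes its material derivative, and $\|\cdot\|_q$ is the norm of $L^q(M)$.

The function $z:=\bar\rho^{-1}(\rho)$ is transported, and $z=y+O(\ep)$, $\nabla z=e_2+O(\ep)$. From now on $\gamma$ and $N^2$ are evaluated at $z$, so they are constant along trajectories. We use the weights
\[
w=w(z)=e^{-|z-z_0|/L},\qquad z_0\in\R,\quad L\ge2,
\]
and no constant depends on $z_0$ or $L$. With $\omega=\pa_xv-\pa_yu$, set
\[
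b:=\pa_yz,\qquad h:=-\pa_xz,\qquad H:=1/b,\qquad \zeta:=-\omega/N^2,\qquad Q:=(b,\zeta).
\]
Then $b=1+O(\ep)$ and $N^2\zeta=\gamma+O(\ep)$. The operator $\pa_*:=b\,\pa_x+h\,\pa_y$ differentiates along the level curves of $\rho$.

\subsection{Short times}
Let $\boldsymbol g:=-\nabla p-\rho e_2$ be the acceleration. We have
\[
\Delta\pa_xp=-\nabla\cdot(2\pa_x\bu\cdot\nabla\bu+\pa_x\rho\,e_2).
\]
The function $\pa_xp$ has zero mean in $x$, and by \eqref{eq:B} its time averages grow at most linearly in $y$. It is therefore given by the Green function of $\Delta$ on the modes $k\ne0$. The second derivatives of that Green function are locally Calder\'on--Zygmund kernels, up to the averaging operator in $x$, and they decay like $e^{-|y|}$. Moreover, $\nabla^\perp\cdot\boldsymbol g=-\pa_x\rho$ and $\nabla\cdot\boldsymbol g=\operatorname{tr}(\nabla\bu)^2$ are bounded. Hence
\begin{equation}\label{eq:press}
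\|w\,\pa_x\boldsymbol g\|_q\lesssim\|w\,\pa_x(\bu,\rho)\|_q\quad(q=2,3),\qquad |\pa_y\boldsymbol g|\lesssim1+|\pa_x\boldsymbol g|.
\end{equation}
The $x$-average of $\boldsymbol g$ is that of $(0,\pa_y(v^2))$, so $\boldsymbol g$ is bounded. It follows that $(\bu,\rho)$ is locally Lipschitz in space and time, and that the flow map $(X,Y)$ is bi-Lipschitz with two time derivatives in $W^{1,3}_{\rm loc}$. This justifies the computations below for almost every particle.

Since $z$ and the area form are transported, $\pa_*$ commutes with the material derivative. Also $\pa_*x=b$, $\pa_*y=h$ and $\omega'=-\pa_x\rho=-N^2h$. Thus
\begin{equation}\label{eq:ode}
b'=b\,\pa_xu+h\,\pa_yu,\qquad h'=b\,\pa_xv-h\,\pa_xu,\qquad \zeta'=h,\qquad (b'',h'')=\pa_*\boldsymbol g .
\end{equation}
Define
\[
R:=|b'|+|h|+|h'|\approx|\pa_x(\bu,\rho)|,\qquad \wR:=R+|b''|+|h''| .
\]
For a time interval $I$, the \emph{oscillation} of a particle and its weighted norms are
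\[
o(I):=\osc_Ib+\osc_I\zeta+\sup_IR\lesssim\ep,\qquad \Omega_q(I):=\|w\,o(I)\|_q .
\]

\begin{lemma}\label{lem:short}
Let $q\in\{2,3\}$.
\begin{enumerate}[label=(\roman*)]
\item $\|w\wR(t)\|_q\lesssim\|wR(t)\|_q$ for almost every $t$.
\item $\Omega_q(I)\le Ce^{C|I|}\|wR(t)\|_q$ for every $t\in I$.
\item There is $\psi_0\in C_c^\infty(-1,1)$ such that, if the solution is $\ep$-close on $[t-1,t+1]$, then
\[
\|wR(t)\|_q\lesssim\sum_{\psi\in\{\psi_0,\psi_0'\}}\Big\|w\int Q'(s)\psi(s-t)\dd s\Big\|_q .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:press} and \eqref{eq:ode}. It says that $f:=(b',h,h')$ satisfies $\|wf'\|_q\lesssim\|wf\|_q$. Gr\"onwall's inequality and the bound $o(I)\lesssim R(t)+\int_I\wR$ give (ii). For (iii), take $\psi_0\ge0$ of unit mass and small support. Then $f(t)$ and $\int f(s)\psi_0(s-t)\dd s$ differ in the weighted norm by at most $\frac12\|wf(t)\|_q$. It remains to integrate by parts in the third component.
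\end{proof}

\subsection{Equations in a time window}
Using $\pa_yu=N^2\zeta+\pa_xv$ in \eqref{eq:ode}, we find $(b^2+h^2)\pa_xv=bh'+hb'-N^2\zeta h^2$. Consequently
\begin{equation}\label{eq:mu}
\mu:=H\pa_yu=N^2H\zeta+H^2h'+O(R^2),\qquad (\pa_yu)'=N^2h+Hh''+O(R\wR).
\end{equation}
Given a time $t_0$, we label each particle by $z$ and by its abscissa $a\in\T$ at time $t_0$. The area element is $H_0\dd a\dd z$, where $H_0:=H(t_0)=1+O(\ep)$, and $\pa_a=H_0\pa_*$. Put $S:=H\pa_zX$. Conservation of area gives $\pa_zY=H+Sh$, so that $\pa_z=S\pa_*+H\pa_y$. Applying this to $u$ and comparing with $\pa_zu=(Sb)'$, we obtain
\begin{equation}\label{eq:grad}
\pa_a(u,Y)=H_0Q',\qquad \pa_z(u,Y)=SQ'+(\mu,H),\qquad S'=H^2\pa_yu=\gamma+O(\ep),\qquad S(t_0)=0.
\end{equation}
Introduce the matrices
\[
\sM:=\begin{pmatrix}0&N^2\\-1&\gamma\end{pmatrix},\qquad \sN:=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
The eigenvalues of $\sM/\gamma$ are $\frac12\pm(\frac14-\cJ)^{1/2}$.

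\begin{lemma}\label{lem:window}
Let $t_0=0\in I$, $P:=H_0(Q-Q(0))$ and $V:=P'$. Then $P$ has zero mean in $a$, and on $I$
\begin{equation}\label{eq:sys}
(\pa_z-\gamma t\,\pa_a)V'=\pa_a\big(\sM V+\sN V''+F\big),\qquad F=E_1'+E_2'',
\end{equation}
where
\[
|E_1|\lesssim\ep\,o(I),\qquad |E_2|\lesssim\ep|t|\,o(I),\qquad |F|\lesssim\ep(1+|t|)\wR .
\]
For $z$ in an interval of length $O(\ell)$, the same holds with $\gamma,N^2$ frozen at a point of that interval and $\ep$ replaced by $\ep+\ell$.
\end{lemma}

\begin{proof}
The mean vanishes because $V=\pa_a(u,Y)$. Let $\widetilde S:=S/H_0-\gamma t$, so that $|\widetilde S'|\lesssim\ep$ and
\[
SQ'=\gamma tV+(\widetilde SP)'-\widetilde S'P .
\]
By \eqref{eq:mu}, $(\mu,H)=(\sM-\gamma)P+\sN V'+O(\ep\,o(I))$ up to a function independent of time. Insert both expressions in \eqref{eq:grad}, differentiate in time, and use $\pa_z\pa_a=\pa_a\pa_z$. This gives \eqref{eq:sys} with $E_2=\widetilde SP$. The bound on $F$ follows by differentiating \eqref{eq:grad} directly,
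\begin{equation}\label{eq:graddot}
\pa_z(u',v)=SQ''+\big(N^2Hh+H^2h''+O(R\wR),\ S'h-H^2b'\big).
\end{equation}
Freezing $\gamma$ and $N^2$ changes them by $O(\ell)$, which produces errors of the same form.
\end{proof}

\section{Rigidity for positive Richardson numbers}\label{sec:reg}

The aim of this section is the following result.

\begin{theorem}\label{thm:liouville}
Assume \eqref{H} and let $0<\beta<\frac12-\nu$. There are $\ep_0,C>0$ such that every solution that is $\ep$-close on an interval $I$, with $\ep\le\ep_0$, satisfies
\[
\|\pa_x(\bu,\rho)(t)\|_{\Lul}\le C\ep\,\big(1+\dist(t,\R\setminus I)\big)^{-\beta}\qquad\text{for }t\in I.
\]
If $I=\R$, the solution is a stratified shear flow. If $I=[0,\infty)$, it converges to one in $L^\infty(M)$ as $t\to\infty$.
\end{theorem}

Let $I_0$ be a compact interval on which the solution is $\ep$-close, and write
\[
d(t):=\dist(t,\R\setminus I_0),\qquad o(t,\tau):=o\big([t-4\tau,t+4\tau]\cap I_0\big),\qquad J_{\tau,j}:=[(j-1)\tau,(j+1)\tau]\cap I_0 .
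\]
The theorem is a consequence of an interior estimate for the oscillation.

\begin{proposition}\label{prop:reg}
There are $\ep_0,L_0$ such that, for $\ep\le\ep_0$, $L\ge2L_0$, $\tau\ge1$, $T>0$ and $q\in\{2,3\}$,
\begin{equation}\label{eq:reg}
\frac1\tau\int_{\{d\ge T\}}\int_M w^2\,o(t,\tau)^q\dd x\dd y\dd t\lesssim\ep^{q-2}\Big(\frac\tau T\Big)^{q\beta}\,\Omega_2(I_0)^2 .
\end{equation}
\end{proposition}

We need two lemmas. The first compares two time scales, up to a lower order term caused by the variation of $\gamma$ and $N^2$. The second controls that term.

\subsection{Comparison of two time scales}

\begin{lemma}\label{lem:scales}
Let $\psi\in C_c^\infty(-2,2)$, $q\in\{2,3\}$, $K\ge32$, $\ep\le K^{-4}$ and $\tau\ge1$. If $I:=[t_0-3K\tau,t_0+3K\tau]\subset I_0$, then
\[
\bigg(\sum_{|j|\le K}\Big\|w\int Q'(t)\,\psi\Big(\frac{t-t_0}\tau-j\Big)\dd t\Big\|_q^q\bigg)^{1/q}
\le CK^{-\frac{\alpha+\beta}2}\,\Omega_q(I)+C_K\tau^{-\frac13}\|wR\|_{L^2(I\times M)},
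\]
with $C$ independent of $K$.
\end{lemma}

\begin{proof}
Take $t_0=0$ and $\ell:=K^{-4}$. Let $\chi(z)$ belong to a partition of unity formed by translates of a bump of width $O(\ell)$, and freeze $\gamma,N^2$ on its support. With $P^\flat:=(\pa_z\chi)\,\pa_a^{-1}P$, Lemma~\ref{lem:window} gives
\[
(\pa_z-\gamma t\pa_a)(\chi P)''=\pa_a\big(\sM(\chi P)'+\sN(\chi P)'''+(\chi E_1)'+(\chi E_2+P^\flat)''\big).
\]
Take the Fourier transform $(a,z)\to(k,\eta)$. Only $k\ne0$ matters, and we set $\lambda:=\eta/(\gamma\tau k)$. From now on we measure time in units of $\tau$, so that $|t|\le3K$. The equation becomes
\[
\cL\big(\widehat{\chi P}{}'\big)=-\widehat{\chi E_1}{}'-\tau^{-1}\big(\widehat{\chi E_2}+\widehat{P^\flat}\big)'',\qquad
\cL:=\gamma(t-\lambda)\pa_t+\sM+\tau^{-2}\sN\pa_t^2 .
\]
Let $e$ be a coordinate vector. Lemma~\ref{lem:test} provides a solution $\Phi_j(t,\lambda):=\Phi(t-\lambda,j-\lambda)$ of $\cL^*\Phi_j=\psi(t-j)e$. Let $\theta$ be a cutoff at scale $K$, equal to $1$ on $[-2K,2K]$ and supported in $(-3K,3K)$. Testing the equation with $\theta\Phi_j$, we get
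\begin{equation}\label{eq:dual}
\int\widehat{\chi P}{}'\cdot e\,\psi(t-j)\dd t=\int\widehat{\chi P}\cdot\Xi_j\dd t+\int\widehat{\chi E_1}\cdot(\theta\Phi_j)'\dd t-\frac1\tau\int\big(\widehat{\chi E_2}+\widehat{P^\flat}\big)\cdot(\theta\Phi_j)''\dd t,
\end{equation}
where
\[
\Xi_j:=\pa_t\big([\cL^*,\theta]\Phi_j\big)=\pa_t\big(-\gamma(t-\lambda)\theta'\Phi_j+\tau^{-2}\sN^{\mathsf T}(2\theta'\Phi_j'+\theta''\Phi_j)\big).
\]

We shall use the following fact. If $|\pa_\lambda^mf|\le A\jap{j-\lambda}^{-m}$ for $m\le2$, then $f(\lambda)$ is a Fourier multiplier on $L^r(M)$, $1<r<\infty$, with norm at most $C_rA$. Indeed, a shear $(a,z)\mapsto(a+cz,z)$ reduces the claim to $j=0$. It then follows from the Marcinkiewicz theorem \cite[Chapter IV]{Stein} and transference \cite{deLeeuw}, uniformly in $\tau$.

On the support of $\theta'$ we have $K\le|t-j|\le4K$ and $|t-\lambda|\lesssim K+\jap{j-\lambda}$. By \eqref{eq:test2},
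\[
|\pa_\lambda^m\Xi_j|\lesssim\big(K^{-2}+K^{-1-\alpha}\jap{j-\lambda}^{\alpha-1}\big)\jap{j-\lambda}^{-m},\qquad m\le2 .
\]
Fix $t$. Since $\alpha<\frac12$, the family $(\Xi_j)_{|j|\le K}$ maps $L^2$ to $\ell^2(L^2)$ with norm $O(K^{-1-\alpha})$. By the fact above, it maps $L^r$ to $\ell^r(L^r)$ with norm $O(K^{-1-\alpha+1/r})$. Take $r=2/(\alpha-\beta)>3$, interpolate, and integrate in $t$. The first term on the right of \eqref{eq:dual} is then $O\big(K^{-(\alpha+\beta)/2}\|\chi\,o(I)\|_q\big)$ in $\ell^q(L^q)$.

By \eqref{eq:test1}, $(\theta\Phi_j)'$ and $(\theta\Phi_j)''$ are $L^q$ multipliers of bounded norm. Since $|E_1|+\tau^{-1}|E_2|\lesssim K\ell\,o(I)$, these two errors contribute $O\big(K^{2+1/q}\ell\,\|\chi\,o(I)\|_q\big)$, which is smaller than the first term.

The multiplier that acts on $(\pa_z\chi)P$ is $O(\tau^{-1}|k|^{-1}\jap{j-\lambda}^{-1})$. Its norms in $L^\infty$ and in $L^6((\Z\setminus\{0\})\times\R)$ are $O(\tau^{-5/6})$. By the Hausdorff--Young inequality, it maps $L^2$ to $L^q$ with that norm. In the original time variable, $|P|\lesssim(K\tau)^{1/2}\|R\|_{L^2(I)}$. So this term contributes at most $C_K\tau^{-1/3}\|R\|_{L^2(I\times\operatorname{supp}\chi)}$.

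Finally, $w$ is comparable to a constant on the support of $\chi$, and $P'=H_0Q'$. We sum over the partition, using $\ell^2\subset\ell^q$ for the last term.
\end{proof}

\subsection{Fast oscillations are controlled by slow ones}
Here we use that $U$ maps $\R$ onto $\R$, so that every wave meets a critical layer.

\begin{lemma}\label{lem:fast}
For each $\tau\ge1$ there is $\Lambda\ge\tau$ with the following property. If $\ep\le\Lambda^{-2}$, $L\ge\Lambda$ and $I:=[t_0-4\Lambda,t_0+4\Lambda]\subset I_0$, then
\[
\|wR\|_{L^2([t_0-\Lambda,t_0+\Lambda]\times M)}\le C\tau^{-\alpha}\Big(\sum_{|j\tau-t_0|\le3\Lambda}\Omega_2(J_{\tau,j})^2\Big)^{1/2}+\tau^{-1}\|wR\|_{L^2(I\times M)},
\]
with $C$ independent of $\tau$.
\end{lemma}

\begin{proof}
We measure time from $t_0$, and unmarked norms are in $L^2(\R\times M)$. Let $\theta$ be a cutoff at scale $\Lambda$, equal to $1$ on $[-\Lambda,\Lambda]$ and supported in $(-2\Lambda,2\Lambda)$. Put $W:=\theta wV$ and $G:=\theta'wV$. By \eqref{eq:sys},
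\begin{gather*}
(\pa_z-\gamma t\pa_a)(W'-G)=\pa_a(\sM W+\sN W''+F_1),\\
F_1:=\theta wF+\theta(\pa_zw)\pa_a^{-1}V'-w\,\sN(2\theta'V'+\theta''V).
\end{gather*}
Lemmas~\ref{lem:short} and~\ref{lem:window} show that
\begin{equation}\label{eq:forcing}
\|F_1\|+\|G\|+\|G_2'\|\lesssim\Lambda^{-1}\|wR\|_{L^2(I\times M)}.
\end{equation}
Use the transform $\widehat f(k,\varpi,z):=\iint fe^{-ika-i\sigma t}\dd a\dd t$, where $\sigma:=\varpi+kU(z)$. It turns $\pa_z-\gamma t\pa_a$ into $\pa_z$. For fixed $k\neq0$ and $\varpi$, we take $\sigma\in\R$ as the independent variable, so that $\pa_z=k\gamma\pa_\sigma$. Then $Z:=\widehat W+i\widehat G/\sigma$ solves
\begin{equation}\label{eq:TG}
\gamma\,\pa_\sigma(\sigma Z)=(\sM-\sigma^2\sN)Z+f,\qquad |f|\lesssim|\widehat F_1|+\tau|\widehat G|+|\sigma\widehat G_2|\quad\text{for }|\sigma|\ge\tfrac1{2\tau}.
\end{equation}
We treat $\sigma>0$, since the case $\sigma<0$ is the same.

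Let $\xi:=(Z_1,\sigma Z_2)$, which is square integrable at infinity. For $\sigma\ge1$, \eqref{eq:TG} reads
\[
\gamma\,\pa_\sigma\xi=-(\xi_2,\xi_1)+O(|\xi|/\sigma+|f|).
\]
Hence $-\pa_\sigma\operatorname{Re}(\xi_1\bar\xi_2)\ge c|\xi|^2-C|f|^2$ for $\sigma\ge\sigma_1$, where $\sigma_1\geq1$ is a large constant. Therefore
\[
\int_{\sigma_1}^\infty|\xi|^2\dd\sigma\lesssim|Z(\sigma_1)|^2+\int_{\sigma_1}^\infty|f|^2\dd\sigma .
\]
On $(0,\sigma_1]$, \eqref{eq:TG} has the form $\sigma\pa_\sigma Z=(\mathsf A+O(\sigma))Z+f/\gamma$, where $\mathsf A$ is the value of $\sM/\gamma-1$ at $\sigma=0$. Here we used \eqref{H} and $|k|\ge1$. The matrix $\mathsf A$ lies in a compact set of matrices whose eigenvalues have real part at most $-\frac12+\nu<-\alpha$. By Gr\"onwall's inequality, the propagator from $\sigma'$ to $\sigma\ge\sigma'$ is $O((\sigma/\sigma')^{-\alpha})$. Averaging over $\sigma'\in[\frac1{2\tau},\frac1\tau]$ and using the previous estimate, we get
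\[
\int_{1/\tau}^\infty\big(|Z|^2+|\sigma Z_2|^2\big)\dd\sigma\le C\tau^{1-2\alpha}\int_{1/2\tau}^{1/\tau}|Z|^2\dd\sigma+C_\tau\int_{1/2\tau}^\infty|f|^2\dd\sigma .
\]
For $|\sigma|\le1/\tau$, the symbol of the average over $[t,t+\tau]$ is bounded below in modulus. Plancherel's theorem and \eqref{eq:forcing} now yield
\[
\|W\|+\|W_2'\|\le C\tau^{-\frac12-\alpha}\Big\|\int_t^{t+\tau}W\Big\|+C_\tau\Lambda^{-1}\|wR\|_{L^2(I\times M)}.
\]
Finally,
\[
\Big|\int_t^{t+\tau}W\Big|\lesssim\theta(t)\,w\,o([t,t+\tau])+\frac\tau\Lambda\int_t^{t+\tau}wR,
\]
and the left side vanishes for $|t|\ge3\Lambda$. The lemma follows by taking $\Lambda$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reg}}
In Steps 1 and 2, the letters $\tau,\tau',K$ denote nonnegative powers of $2$. Set $d_{\tau,j}:=d(j\tau)/\tau$ and
\[
\mathcal M_q:=\sup_\tau\big\|d_{\tau,j}^\beta\,\Omega_q(J_{\tau,j})\big\|_{\ell^q_j},\qquad D:=\|d^\beta wR\|_{L^2(I_0\times M)} .
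\]
Both quantities are finite.

\smallskip\noindent\underline{Step 1.} We show that $\mathcal M_q\lesssim\Omega_q(I_0)+D$.

Fix $\phi\in C_c^\infty(-\frac12,\frac12)$, nonnegative and of unit mass, and let $Q_{\tau,j}:=\tau^{-1}\int Q(t)\phi(t/\tau-j)\dd t$. For $|i|\le2$, the difference $Q_{\tau/2,2j+i}-Q_{\tau,j}$ equals $\int Q'\psi(t/\tau-j)\dd t$ for a function $\psi\in C_c^\infty(-2,2)$ that depends only on $i$. Let $\Psi$ consist of these five functions and of $\psi_0,\psi_0'$ from Lemma~\ref{lem:short}. Put
\[
c_{\tau,j}:=\max_{\psi\in\Psi}\Big|\int Q'(t)\psi(t/\tau-j)\dd t\Big| .
\]
Suppose that $d_{\tau,j}\ge20K$ and $|j-iK|\le K$. The interval $I$ of Lemma~\ref{lem:scales} centred at $iK\tau$ is covered by the $J_{K\tau,i'}$ with $|i'-i|\le2$, and $d\approx d(j\tau)$ on $I$. Summing that lemma over $i$ gives
\begin{equation}\label{eq:coef}
\Big(\sum_{d_{\tau,j}\ge20K}d_{\tau,j}^{q\beta}\|wc_{\tau,j}\|_q^q\Big)^{1/q}\le CK^{-\frac{\alpha-\beta}2}\mathcal M_q+C_KD .
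\end{equation}
Now let $d_{\tau,j}\ge30K$ and $t\in J_{\tau,j}$. We pass from $Q_{\tau,j}$ to $Q(t)$ through the means $Q_{\tau',j'}$, where $\tau'<\tau$ and $j'$ is the integer nearest to $t/\tau'$. This shows that
\[
o(J_{\tau,j})\lesssim\sum_{2\le\tau'\le\tau}\ \max_{|j'\tau'-j\tau|\le2\tau}c_{\tau',j'}+\max_{|j'-j\tau|\le2\tau}o(J_{1,j'}).
\]
By Lemma~\ref{lem:short}, $\Omega_q(J_{1,j'})\lesssim\|wc_{1,j'}\|_q$. All the indices that occur satisfy $d_{\tau',j'}\ge20K$ and $d_{\tau,j}\approx(\tau'/\tau)d_{\tau',j'}$. We bound each maximum by an $\ell^q$ sum, apply \eqref{eq:coef} at scale $\tau'$, and sum the geometric series $\sum(\tau'/\tau)^\beta$. There remain $O(K)$ indices $j$ with $0<d_{\tau,j}<30K$, which we estimate trivially. Thus
\[
\mathcal M_q\le CK^{-\frac{\alpha-\beta}2}\mathcal M_q+C_K\big(\Omega_q(I_0)+D\big),
\]
and we fix $K$ large enough to absorb the first term.

\smallskip\noindent\underline{Step 2.} We show that $D\lesssim\Omega_2(I_0)$.

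Multiply the estimate of Lemma~\ref{lem:fast} by $d(t_0)^\beta$ and take the $\ell^2$ sum over $t_0\in\Lambda\Z$ with $d(t_0)\ge10\Lambda$. On the set $\{d\le11\Lambda\}$, use $\|wR(t)\|_2\le\Omega_2(I_0)$. We obtain
\[
D\le C\tau^{\beta-\alpha}\mathcal M_2+C\tau^{-1}D+C_\tau\Omega_2(I_0).
\]
By Step 1, the claim follows once $\tau$ is fixed large enough. This determines $\Lambda$, $\ep_0$ and $L_0:=\Lambda$. For all $L\ge L_0$ we conclude that $\mathcal M_q\lesssim\Omega_q(I_0)+\Omega_2(I_0)$.

\smallskip\noindent\underline{Step 3.} Let $\tau\ge1$ be real. If $d(t)\ge20\tau$, then $[t-4\tau,t+4\tau]$ lies in some $J_{\tau',j}$ with $\tau'\in[8\tau,16\tau)$ dyadic and $d(j\tau')\ge d(t)/2$. The set $\{T\le d\le20\tau\}$ has measure at most $40\tau$, and it is empty unless $T\le20\tau$. Hence
\begin{equation}\label{eq:regq}
\frac1\tau\int_{\{d\ge T\}}\|w\,o(t,\tau)\|_q^q\dd t\lesssim\Big(\frac\tau T\Big)^{q\beta}\big(\Omega_q(I_0)+\Omega_2(I_0)\big)^q .
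\end{equation}
This is \eqref{eq:reg} for $q=2$. For $q=3$, apply \eqref{eq:regq} with the weights $w_{z_1}:=e^{-|z-z_1|/L_0}$. Since $o\lesssim\ep$, for these weights $(\Omega_3+\Omega_2)^3\lesssim\ep\,\Omega_2^2$. If $L\ge2L_0$, then $\int w(z_1)^2w_{z_1}(z)^n\dd z_1\approx w(z)^2$ for $n=2,3$. Multiplying by $w(z_1)^2$ and integrating in $z_1$ proves \eqref{eq:reg}. \qed

\subsection{Proof of Theorem~\ref{thm:liouville}}
Take $L=2L_0$, so that $\Omega_2(I_0)\lesssim\ep$ for every compact $I_0\subset I$. We have $R(t)\le o(t',1)$ for $|t-t'|\le1$. So \eqref{eq:reg} with $\tau=1$ gives the stated estimate when $d(t)\ge2$, and otherwise it is trivial. If $I=\R$, then $\pa_x(\bu,\rho)=0$. Hence $v=0$, and \eqref{eq:B} shows that $u$ and $\rho$ do not depend on time.

If $I=[0,\infty)$, then \eqref{eq:reg} also gives $\int_T^\infty\|wR\|_2^2\dd t\lesssim\ep^2T^{-2\beta}$. For $f\in\{u,\rho\}$ we have $\pa_t\int_\T f\dd x=-\pa_y\int_\T fv\dd x$, and $|\int_\T fv\dd x|\lesssim\int_\T R^2\dd x$ by Poincar\'e's inequality. Thus every mollification of $\int_\T f\dd x$ converges uniformly in $y$. Together with the Lipschitz bound and the decay of $\pa_x(\bu,\rho)$, this implies uniform convergence to a shear flow. \qed

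\section{One-sided rigidity under the Miles--Howard condition}\label{sec:action}

In this section we prove the main theorem.

\begin{theorem}\label{thm:escape}
Assume \eqref{H} and $\inf\cJ>\frac14$, and let $\frac13<\beta<\frac12$. There are $\ep_0,C>0$ such that every solution that is $\ep$-close on $[0,T_*]$, with $\ep\le\ep_0$, satisfies
\[
\|\pa_x(\bu,\rho)(t)\|_{\Lul}\le C\ep\,(1+T_*)^{\frac12-2\beta}\qquad\text{for all }t\in[0,T_*].
\]
\end{theorem}

Now $\nu=0$, so Proposition~\ref{prop:reg} holds for this $\beta$. The new ingredient is an estimate for the change of $Q$ at times of order $T$ by its oscillation up to much later times.

\begin{proposition}\label{prop:action}
Let $\psi\in C_c^\infty(2,10)$, $T\ge8$, $K\ge16$ and $L\ge2L_0$. If the solution is $\ep$-close on $I_0:=[T/2,4KT]$, with $\ep$ as in Proposition~\ref{prop:reg}, then
\[
\Big\|w\int Q'(t)\psi(t/T)\dd t\Big\|_2^2\le C_\psi\Big(\frac{\log^2K}K+C_K\ep+C_K\frac{T^{1-2\beta}}L\Big)\Omega_2(I_0)^2 .
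\]
\end{proposition}

\subsection{The wave action identity}
Write $\Lambda:=KT$ and $\Omega:=\Omega_2(I_0)$, and use the labels $(a,z)$ at any time in $I_0$. Let $\theta_0$ be smooth and nonincreasing, equal to $1$ near $(-\infty,1]$ and to $0$ near $[2,\infty)$. Define
\[
\theta(t):=\theta_0(t/\Lambda),\qquad \chi(t):=\int_T^t\big(1-\theta_0(s/T)\big)\frac{\mathrm ds}s .
\]
Then $\chi=0$ for $t\le T$ and $\chi'=1/t$ for $t\ge2T$. On $[T,2\Lambda]$ we have
\begin{equation}\label{eq:chi}
\chi\le\log(2K),\qquad \chi^2\le2\Lambda\log^2(2K)\,\chi' .
\end{equation}
Along each trajectory we use the fractional integrals
\[
\cW f(t):=\int_t^\infty(s-t)^{-1/2}f(s)\dd s,\qquad \cW_1f(t):=\int_t^\infty(s-t)^{1/2}f(s)\dd s .
\]
They commute with $\pa_t$, $\pa_*$ and $\pa_z$, and $\pa_t\cW_1=-\frac12\cW$. For each particle, set
\[
f:=\cW(\theta u'),\qquad g:=\cW(\theta v),\qquad \cI:=\int_T^{2\Lambda}\chi\,\big(\pa_*f\,\pa_zg-\pa_zf\,\pa_*g\big)\dd t .
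\]

The bracket, multiplied by the area element, is the Jacobian $(\pa_af\,\pa_zg-\pa_zf\,\pa_ag)\dd a\dd z$. Its integral against $w^2$ equals $\int\pa_z(w^2)f\,\pa_ag\dd a\dd z$. By Poincar\'e's inequality in $a$, this is $O(L^{-1}\|w\pa_*f\|_2\|w\pa_*g\|_2)$.

Here $\pa_*f=\cW(\theta b'')$ and $\pa_*g=\cW(\theta h')$. Split the kernel of $\cW$ at $s-t=1$ and integrate by parts where $s-t>1$. Young's inequality then bounds both functions in $L^2(T,2\Lambda)$ by $C\|\wR\|_{L^2(T,2\Lambda)}$. Lemma~\ref{lem:short} and Proposition~\ref{prop:reg} give
\begin{equation}\label{eq:null}
\Big|\int_Mw^2\,\cI\Big|\le C_KL^{-1}T^{-2\beta}\,\Omega^2 .
\end{equation}

It remains to bound $\cI$ from below, one particle at a time. We write $(f_1\otimes f_2)(t_1,t_2):=f_1(t_1)f_2(t_2)$ and $\pa_i:=\pa_{t_i}$. By \eqref{eq:grad}, $\cI=\iint\mathcal K\,\cD\dd t_1\dd t_2$, where
\begin{align}
\mathcal K&:=\theta(t_1)\theta(t_2)\int\chi(t)(t_1-t)_+^{-1/2}(t_2-t)_+^{-1/2}\dd t,\notag\\
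\cD&:=b''\otimes\pa_zv-\pa_zu'\otimes h'=\pa_1\pa_2\big[b'\otimes H-\mu\otimes h+(S(t_2)-S(t_1))\,b'\otimes h\big].\label{eq:D}
\end{align}
For $c=(c_1,c_2,c_3)$, define the quadratic expression
\[
\cD^c:=-c_1(b''\otimes b'+h''\otimes h')-c_2\,h\otimes h'+c_3\,\pa_2\big[(t_2-t_1)\,b''\otimes h\big].
\]
As we shall see, it approximates $\cD$ near the time $t$ when $c$ equals
\[
c(t):=(H^2,\,N^2H,\,N^2H^2\zeta)(t)=c^0+O(\ep),\qquad c^0:=(1,N^2,\gamma).
\]
We first study $\cI_0:=\iint\mathcal K\,\cD^{c^0}$, and then the difference $\cI-\cI_0$.

\subsection{Positivity of the quadratic part}
Let
\[
A:=\cW\big(\theta\,(b',h,h')\big),\qquad B:=\cW_1\big(\theta'\,(b',h,h')\big).
\]

\begin{lemma}\label{lem:positive}
With constants $c,C>0$ independent of $K$,
\[
\int_Mw^2\,\cI_0\ge c\int_Mw^2\int\chi'|A|^2\dd t-C\,\frac{\log^2K}{\Lambda}\,\Omega^2 .
\]
\end{lemma}

\begin{proof}
We have
\[
\cW\big(\theta(b'',h',h'')\big)=A'+2B',\qquad \cW_1\big(\theta(b'',h',h'')\big)=-\tfrac12A-B .
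\]
Writing $t_2-t_1=(t_2-t)-(t_1-t)$, we see that $\cI_0$ is the integral of $\chi$ times
\begin{multline*}
-(A_1'+2B_1')A_1-(A_3'+2B_3')A_3-N^2A_2(A_2'+2B_2')\\
+\gamma(A_1'+2B_1')(\tfrac12A_2-B_2)+\gamma(\tfrac12A_1+B_1)(A_2'+2B_2').
\end{multline*}
This expression equals $-\frac12\mathcal A'+\gamma(A_2B_1-A_1B_2)'+O\big((|A|+|B|)|B'|\big)$, where
\[
\mathcal A:=A_1^2-\gamma A_1A_2+N^2A_2^2+A_3^2 .
\]
The Miles--Howard condition gives $\mathcal A\ge c|A|^2$. We integrate by parts, noting that $\chi(T)=0$ and that $A,B$ vanish at $2\Lambda$. Using \eqref{eq:chi} and $|B|^2\le2\Lambda\int_T^{2\Lambda}|B'|^2$, we obtain
\[
\cI_0\ge c\int\chi'|A|^2\dd t-C\Lambda\log^2K\int_T^{2\Lambda}|B'|^2\dd t .
\]
Let $F:=(b,\zeta,h)-(b,\zeta,h)(\Lambda)$, so that $-2B'=\cW((\theta'F)')-\cW(\theta''F)$. The operator $\cW\pa_t$ maps $\dot H^{1/2}(\R)$ to $L^2(\R)$. Hence
\[
\Lambda^2\int_T^{2\Lambda}|B'|^2\dd t\lesssim o(I_0)^2+\iint_{[\Lambda,2\Lambda]^2}\frac{|F(t)-F(s)|^2}{|t-s|^2}\dd t\dd s .
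\]
With $\tau=|t-s|$, we have $|F(t)-F(s)|\lesssim o(t,\tau)$ if $\tau\ge1$, and $|F(t)-F(s)|\lesssim\tau\,o(t,1)$ if $\tau\le1$. Since $d\ge\Lambda/2$ on $[\Lambda,2\Lambda]$, Proposition~\ref{prop:reg} bounds the integral of the right side against $w^2$ by $C\Omega^2$.
\end{proof}

\subsection{The nonlinear error}
The direct estimate $c(t)-c^0=O(\ep)$ is not enough, because it destroys the cancellation that makes $\cI_0$ small. We therefore freeze the coefficients separately at each time scale.

\begin{lemma}\label{lem:error}
We have $\int_Mw^2|\cI-\cI_0|\le C_K\,\ep\,T^{-1}\Omega^2$.
\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $K$. Let $m:=(t_1+t_2)/2$, $r:=(t_2-t_1)/2$ and $\hat\tau:=\max(\tau,1)$. We abbreviate
\[
o:=o(m,\hat\tau),\qquad e:=o+\ep\hat\tau/T,
\]
and define
\[
\cE(\tau):=\tau^{-2}\int_T^{2\Lambda}e\,o^2\dd m\quad\text{if }\tau\ge1,\qquad
\cE(\tau):=\tau\int_T^{2\Lambda}\Big(o(t,1)+\frac\ep T\Big)\wR^2\dd t\quad\text{if }\tau<1 .
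\]
We shall prove that, for almost every particle,
\begin{equation}\label{eq:errorclaim}
|\cI-\cI_0|\lesssim\int_0^{2\Lambda}\cE(\tau)\frac{\mathrm d\tau}\tau .
\end{equation}
This suffices. Indeed, Proposition~\ref{prop:reg} gives, for $\tau\ge1$,
\[
\int_Mw^2\cE(\tau)\lesssim\frac{\ep\,\Omega^2}T\Big(\Big(\frac\tau T\Big)^{3\beta-1}+\Big(\frac\tau T\Big)^{2\beta}\Big).
\]
For $\tau<1$, the same integral is bounded by $C\tau$ times the right side at $\tau=1$. To see this, use H\"older's inequality and Lemma~\ref{lem:short}(i) with the weights $w$ and $w^{2/3}$. Since $3\beta>1$, integration in $\tau$ yields the lemma.

\smallskip\noindent\underline{Step 1: decomposition of the kernel.}
Let $\varphi_n(x):=(1-x^2)_+^{n-1/2}$. The substitution $t=m-\tau$ gives
\[
\mathcal K=\theta(t_1)\theta(t_2)\int_0^\infty\chi(m-\tau)\,\varphi_0(r/\tau)\frac{\mathrm d\tau}\tau .
\]
We have $\varphi_n(r/\tau)=\big(1+\frac{\tau\pa_\tau}{2n+1}\big)\varphi_{n+1}(r/\tau)$. Six integrations by parts lead to
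\[
\mathcal K=\int_0^{2\Lambda}\Gamma\,\varphi(r/\tau)\frac{\mathrm d\tau}\tau,\qquad \varphi:=\varphi_6\in C^5,\qquad
\Gamma:=\theta(t_1)\theta(t_2)\prod_{n=0}^5\Big(1-\frac{\tau\pa_\tau}{2n+1}\Big)\chi(m-\tau).
\]
The integrand is supported where $|r|\le\tau\le m-T$ and $t_1,t_2\in[T,2\Lambda]$. The amplitude $\Gamma(t_1,t_2,\tau)$ is symmetric in $t_1,t_2$, and its derivatives of order $n$ are $O(T^{-n})$.

With $\phi$ as in the proof of Proposition~\ref{prop:reg}, define the coefficients at scale $\tau$ by
\[
\tilde c(m,\tau):=c^0+\theta_0(8\tau/T)\int\big(c(m+\hat\tau s)-c^0\big)\phi(s)\dd s .
\]
The oscillation of $c$ on an interval $I$ is $O(o(I))$. Hence, for $t\in I_0$ with $|t-m|\le\hat\tau$ and for $0\le n\le4$,
\begin{equation}\label{eq:ctilde}
|\tilde c-c^0|\lesssim\ep,\qquad |\tilde c-c(t)|+\hat\tau^{n+1}\big(|\pa_m^{n+1}\tilde c|+|\pa_m^n\pa_\tau\tilde c|\big)\lesssim e .
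\end{equation}
Only the oscillation on $[m-\hat\tau,m+\hat\tau]\cap I_0$ enters these bounds. We split $\cD-\cD^{c^0}=(\cD-\cD^{\tilde c})+\cD^{\tilde c-c^0}$.

\smallskip\noindent\underline{Step 2: the first part.}
We claim that $|\iint\Gamma\varphi(r/\tau)(\cD-\cD^{\tilde c})|\lesssim\cE(\tau)$.

If $\tau<1$, then \eqref{eq:graddot} and \eqref{eq:ctilde} give $|\cD-\cD^{\tilde c}|\lesssim\big(o([m-1,m+1])+\ep/T\big)\,\wR\otimes\wR$ for $|r|\le\tau$, and the claim follows.

If $\tau\ge1$, use a smooth partition of unity in $m$ to split $\Gamma\varphi(r/\tau)$ into pieces $k$, each supported where $|m-m_0|\le\tau/2$ for some $m_0\in[T,2\Lambda]$. The derivatives of $k$ of order $n\le5$ are $O(\tau^{-n})$. On one piece we may replace $o$ by the oscillation on $[m_0-2\tau,m_0+2\tau]\cap I_0$, which is at most $o(m,\tau)$ there. With $c=c(m_0)$, Taylor's formula and \eqref{eq:mu} give
\[
H=\text{const}-c_1b+f_1,\qquad \mu=\text{const}-c_3b+c_2\zeta+c_1h'+f_2,\qquad S=c_3t+f_3,
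\]
where $f_1,f_2=O(o^2)$ and $f_3'=O(o)$. The constants disappear in \eqref{eq:D}, so that
\[
\cD-\cD^{c}=\pa_1\pa_2\big[b'\otimes f_1-f_2\otimes\zeta'+(f_3(t_2)-f_3(t_1))\,b'\otimes\zeta'\big].
\]
Integrate against $k$ and move $\pa_1\pa_2$ onto $k$. Then integrate by parts to replace $b'$ and $\zeta'$ by $b-b(m_0)$ and $\zeta-\zeta(m_0)$. No derivative falls on $f_1$ or $f_2$, and at most one falls on $f_3$. The result is $O(o^3/\tau)$.

In $\iint k\,\cD^{c-\tilde c}$ we likewise move all derivatives off $b$, $\zeta$ and $h$. By \eqref{eq:ctilde}, the result is $O(e\,o^2/\tau)$. Summing over the pieces proves the claim.

\smallskip\noindent\underline{Step 3: the second part.}
Put $\Gamma_i:=\Gamma\,(\tilde c_i-c_i^0)$. These amplitudes are symmetric. By \eqref{eq:ctilde}, their first derivatives in $t_1,t_2,\tau$ are $O(e/\hat\tau)$, and each further derivative in $t_1,t_2$ gives another factor $1/\hat\tau$. The point is that only derivatives of $\Gamma_i$ contribute. For $F\in\{b',h,h'\}$, symmetry gives
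\begin{equation}\label{eq:cancel1}
\iint\Gamma_i\,\varphi(r/\tau)\,F'\otimes F=\iint\Gamma_i\,\varphi(r/\tau)\,F\otimes F'=-\frac12\iint(\pa_1\Gamma_i+\pa_2\Gamma_i)\,\varphi(r/\tau)\,F\otimes F .
\end{equation}
For the remaining term, we integrate by parts in $t_2$, use $2r\,\pa_2[\varphi(r/\tau)]=-\tau\pa_\tau[\varphi(r/\tau)]$, and integrate by parts in $\tau$:
\begin{equation}\label{eq:cancel2}
\int\!\!\iint\Gamma_3\,\varphi(r/\tau)\,\pa_2[2r\,b''\otimes h]\frac{\mathrm d\tau}\tau
=-\int\!\!\iint\big(2r\,\pa_2\Gamma_3+\tau\pa_\tau\Gamma_3\big)\varphi(r/\tau)\,b''\otimes h\,\frac{\mathrm d\tau}\tau .
\end{equation}
There are no boundary terms: for $r\ne0$, the function $\Gamma_3\varphi(r/\tau)$ vanishes for small and for large $\tau$.

If $\tau<1$, the double integrals on the right of \eqref{eq:cancel1} and \eqref{eq:cancel2} are directly $O(\cE(\tau))$. If $\tau\ge1$, we split them into pieces as in Step 2 and move the derivatives off $b$, $\zeta$ and $h$. In \eqref{eq:cancel1} the amplitude is $O(e/\tau)$ and two derivatives are moved. In \eqref{eq:cancel2} it is $O(e)$ and three are moved. Each piece is therefore $O(e\,o^2/\tau)$, and their sum is $O(\cE(\tau))$. This proves \eqref{eq:errorclaim}.
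\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:action}]
By \eqref{eq:null} and Lemmas~\ref{lem:positive} and~\ref{lem:error},
\begin{equation}\label{eq:Abound}
T\int_Mw^2\int_{2T}^{\infty}|A|^2\frac{\mathrm dt}t\lesssim\Big(\frac{\log^2K}K+C_K\ep+C_K\frac{T^{1-2\beta}}L\Big)\Omega^2 .
\end{equation}
Let $g_0(t):=\pi^{-1}\int_{-\infty}^t(t-s)^{-1/2}\psi'(s)\dd s$. This function vanishes for $t\le2$, and it is $O(t^{-3/2})$ because $\int\psi'=0$. Abel's inversion formula reads $\psi(s)=\int_{-\infty}^s(s-t)^{-1/2}g_0(t)\dd t$. Since $\theta=1$ on the support of $\psi(\cdot/T)$, it follows that
\[
\int Q'(s)\psi(s/T)\dd s=T^{-1/2}\int(A_1,A_2)(t)\,g_0(t/T)\dd t .
\]
By the Cauchy--Schwarz inequality, the square of this quantity is at most $T\int t\,g_0^2\dd t\cdot\int_{2T}^\infty|A|^2\dd t/t$. We conclude by \eqref{eq:Abound}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:escape}}
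The map $(u,v,\rho)(t,x,y)\mapsto(u,-v,\rho)(-t,-x,y)$ preserves both \eqref{eq:B} and the shear flow. Each $t\in[0,T_*]$ is at distance at least $T_*/2$ from one endpoint, so it is enough to treat $t=0$. We may assume that $T_*$ is a large power of $2$. Below, $T$ and $K$ are powers of $2$. Set
\[
\mathcal M:=\max_{1\le T\le T_*/2}T^{-\beta}\,\Omega_2([T,2T]).
\]
Summing a geometric series gives $\Omega_2([1,T])\lesssim T^\beta\mathcal M$ for $T\le T_*$.

Let $\eta$ be a small negative power of $2$. We claim that there is a finite set $\Psi_\eta\subset C_c^\infty(2,10)$ such that, for $8\le T\le T_*/16$,
\begin{equation}\label{eq:finite}
\Omega_2([4T,8T])\le C\eta^\beta\,\Omega_2([2T,16T])+C_\eta\sum_{\psi\in\Psi_\eta}\Big\|w\int Q'(t)\psi(t/T)\dd t\Big\|_2 .
\end{equation}
Suppose first that $\tau:=\eta T\ge1$. With $j,j'\in[4/\eta,8/\eta]$, we have
\[
o([4T,8T])\lesssim\max_jo(J_{\tau,j})+\max_{j,j'}|Q_{\tau,j}-Q_{\tau,j'}| .
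\]
We bound the first maximum by an $\ell^2$ sum and apply Proposition~\ref{prop:reg} on $[2T,16T]$. Each difference in the second has the form $\int Q'\psi(t/T)\dd t$ with $\psi$ independent of $T$. For the finitely many $T<1/\eta$, \eqref{eq:finite} follows from parts (ii) and (iii) of Lemma~\ref{lem:short} at $t=4T$. This proves the claim.

Combine \eqref{eq:finite} with Proposition~\ref{prop:action}. For $8\le T\le T_*/(4K)$ we get
\[
T^{-\beta}\Omega_2([4T,8T])\le\kappa\mathcal M,\qquad
\kappa:=C\eta^\beta+C_\eta K^{\beta-\frac12}\log K+C_{\eta,K}\Big(\ep+\frac{T_*^{1-2\beta}}L\Big)^{1/2}.
\]
Moreover, $\Omega_2([1,32])\lesssim\Omega_2([32,64])$ by Lemma~\ref{lem:short}(ii). Hence all terms with $T\le T_*/K$ in the definition of $\mathcal M$ are at most $C_1\kappa\mathcal M$, where $C_1$ is independent of $\eta$ and $K$.

We choose $\eta$ small, then $K$ large, then $\ep_0$ small, and finally $L=C_2T_*^{1-2\beta}$ with $C_2\ge2L_0$ large, so that $C_1\kappa\le\frac12$. The maximum is then attained at some $T>T_*/K$. Since $o\lesssim\ep$ and $\|w\|_2\lesssim L^{1/2}$,
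\[
\|wR(0)\|_2\lesssim\Omega_2([1,2])\le\mathcal M\lesssim T_*^{-\beta}\,\ep\,L^{1/2}\lesssim\ep\,T_*^{\frac12-2\beta}.
\]
The centre $z_0$ of the weight is arbitrary, and the theorem follows. \qed

\section{Couette flow in the periodic channel}\label{sec:channel}

We now pose \eqref{eq:B} in $\T\times[-1,1]$, with $v=0$ on the walls.

\begin{theorem}\label{thm:channel}
Let $\cJ>0$ be a constant.
\begin{enumerate}[label=(\arabic*)]
\item If $\cJ<\frac14$, there is $\ep_0>0$ such that every $C^2$ solution with $\|(\bu,\rho)(t)-((y,0),-\cJ y)\|_{C^1}\le\ep_0$ for all $t\in\R$ is a stratified shear flow.
\item If $\cJ>\frac14$, then for every $k$ there are $x$-dependent travelling waves arbitrarily close to $((y,0),-\cJ y)$ in $C^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The slope $\sigma:=-\pa_x\rho/\pa_y\rho$ of the level curves of $\rho$ solves the Riccati equation
\[
\sigma'=\pa_xv-2\sigma\,\pa_xu-\sigma^2\pa_yu .
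\]
We integrate it, as in Hopf's argument \cite{Hopf}, but against the weight $f:=-\omega-\frac12$. This weight satisfies $f'=-\sigma\pa_y\rho$ and $-\int f\pa_xv=\int|\nabla v|^2$. For $F:=-\int f\sigma$ we obtain
\[
\frac{\mathrm dF}{\mathrm dt}=\int(\pa_xv)^2+(\pa_xu+f\sigma)^2+(f\pa_yu-f^2+\pa_y\rho)\,\sigma^2 .
\]
The last coefficient is $\frac14-\cJ+O(\ep_0)>0$, so $\mathrm dF/\mathrm dt\ge cF^2$. A function on $\R$ with this property vanishes identically. Hence $\sigma=0$ and $\pa_x\bu=0$.

(2) Let $c<-1$, let $\xi$ vanish on the walls, and put $Y:=y+\xi$. By \cite[Lemma 7.2]{NPP}, the stream function $-\frac12(Y-c)^2$ and the density $-\cJ Y$ form a steady state provided that
\[
(Y-c)^2\Delta\xi+(Y-c)\big(|\nabla\xi|^2+2\pa_y\xi\big)+\cJ\xi=0 .
\]
A Galilean transformation turns it into a travelling wave of speed $c$, which is Couette flow when $\xi=0$. We use the unknown $g:=(y-c)\xi$ and divide the equation by $y-c$. The linearization at $g=0$ is $\pa_x^2-\mathcal H_c$, where $\mathcal H_c:=-\pa_y^2-\cJ(y-c)^{-2}$ with Dirichlet conditions.

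The first eigenvalue of $\mathcal H_c$ tends to $\pi^2/4$ as $c\to-\infty$. It tends to $-\infty$ as $c\to-1$, because $\frac14$ is the optimal constant in Hardy's inequality. Fix $c$ so that it equals $-1$.

We check that $0$ is not an eigenvalue. Let $r:=\log\frac{1-c}{y-c}$, which ranges over an interval $[0,\ell]$. A function in the kernel would be a multiple of $\sqrt{y-c}\,\sin(n\pi r/\ell)$, with $n^2\pi^2/\ell^2=\cJ-\frac14$ and $n\ge2$. The function $g=\sqrt{y-c}\,\sin(\pi r/\ell)$ would then satisfy
\[
\int g\,\mathcal H_cg\dd y\le-\frac{3\pi^2}{2\ell},\qquad \int g^2\dd y=\frac{\pi^2\coth(\ell/2)}{\ell^2+\pi^2}.
\]
Since $\ell\coth(\ell/2)\le\ell+2$, its Rayleigh quotient would be less than $-1$, a contradiction.

Among functions even in $x$, the kernel of the linearization is therefore spanned by $g_1(y)\cos x$, where $g_1$ is the first eigenfunction. The linearization is symmetric and Fredholm of index zero from $C^{k+2,1/2}$, with Dirichlet conditions, to $C^{k,1/2}$. Transversality in $c$ holds because $\int(y-c)^{-3}g_1^2\dd y>0$. The Crandall--Rabinowitz theorem \cite{CR} provides the desired solutions.
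\end{proof}

\appendix

\section{Test functions for the adjoint system}\label{app}

Let $\gamma,N^2$ be the values of the coefficients at some point, let $\alpha$ be as in \eqref{eq:exponents}, and let $\vartheta\in(0,1]$. We consider
\[
\cL^*\Phi:=-\gamma\,\pa_s(s\Phi)+\sM^{\mathsf T}\Phi+\vartheta^2\sN^{\mathsf T}\pa_s^2\Phi .
\]
This operator becomes singular at $s=0$ as $\vartheta\to0$. We obtain uniform bounds by solving outwards from that point.

\begin{lemma}\label{lem:test}
For each $\psi\in C_c^\infty((-2,2);\R^2)$ there is a smooth function $\Phi(s,d)$ on $\R^2$ such that $\cL^*\Phi=\psi(s-d)$ and, for $n,m\le2$,
\begin{align}
|\pa_s^n(\pa_s+\pa_d)^m\Phi|&\lesssim\jap d^{-1-m}&&\text{for all }s,\label{eq:test1}\\
|\pa_s^n(\pa_s+\pa_d)^m\Phi|&\lesssim\jap d^{\alpha-1-m}\big(\jap d+|s-d|\big)^{-\alpha-n}&&\text{for }|s-d|\ge20.\label{eq:test2}
\end{align}
The constants are independent of $\vartheta$ and of the point at which $\gamma,N^2$ are evaluated.
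\end{lemma}

\begin{proof}
Here primes denote derivatives in $s$, and $\psi$ is evaluated at $s-d$. Let $\mathfrak p(s):=\gamma^2s^2+\vartheta^2$ and $\varphi:=\Phi_1$. The system is equivalent to
\begin{equation}\label{eq:scalar}
(\mathfrak p\varphi')'+N^2\varphi=g:=\psi_2-\gamma s\psi_1',\qquad \Phi_2=-\gamma(s\varphi)'-\psi_1 .
\end{equation}
For $s\ge1$, write the homogeneous equation as a system for $(\varphi,s\varphi')$ in the variable $\log s$. Its matrix differs by $O(s^{-2})$, together with all derivatives, from a constant matrix with eigenvalues $-\frac12\pm(\frac14-\cJ)^{1/2}$. By Gr\"onwall's inequality, the propagator from $\sigma\ge1$ to $s\ge\sigma$ is $O((s/\sigma)^{-\alpha})$. The equation shows that the same bound holds after applying any powers of $s\pa_s$ and $\sigma\pa_\sigma$. We call kernels with these bounds \emph{admissible}.

By a partition of unity in $d$ and the symmetry $s\mapsto-s$, it suffices to treat two cases.

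\smallskip\noindent\underline{Case $d\ge4$.}
We take the solution that vanishes for $s\le d-2$. It is $\varphi(s)=\int_{\sigma<s}G(s,\sigma)g(\sigma)\dd\sigma/\sigma$, where $G$ is admissible, $G(s,s)=0$ and $\pa_\sigma G(s,s)=-s/\mathfrak p(s)$. We integrate by parts in the term containing $\psi_1'$ and then compute $\Phi_2$ from \eqref{eq:scalar}. This gives
\[
\Phi(s,d)=\int_{\sigma<s}\mathcal G(s,\sigma)\,\psi(\sigma-d)\frac{\mathrm d\sigma}\sigma-\frac{\vartheta^2}{\mathfrak p(s)}\psi_1(s-d)\,e_2
\]
with an admissible matrix $\mathcal G$. In the integral, $\sigma\approx d$. The operator $\pa_s+\pa_d$ acts as $\pa_s+\pa_\sigma$ on $\mathcal G/\sigma$ and as $\pa_s$ on $1/\mathfrak p$, so it gains a factor $1/d$. Both estimates follow.

\smallskip\noindent\underline{Case $|d|\le5$.}
Now $g$ is supported in $[-7,7]$. Differentiating \eqref{eq:scalar} $n$ times gives
\begin{equation}\label{eq:diff}
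\mathfrak p\,\varphi^{(n+2)}+2(n+1)\gamma^2s\,\varphi^{(n+1)}+k_n\varphi^{(n)}=g^{(n)},\qquad k_n:=\gamma^2n(n+1)+N^2>0 .
\end{equation}
Set $a_6=a_7=0$, and define $a_5,\dots,a_0$ by $\vartheta^2a_{n+2}+k_na_n=g^{(n)}(0)$. Let $\varphi$ be the solution with $\varphi(0)=a_0$ and $\varphi'(0)=a_1$. By \eqref{eq:diff}, $\varphi^{(n)}(0)=a_n$ for $n\le7$. Thus $f:=\varphi^{(6)}$ satisfies $f(0)=f'(0)=0$ and
\[
\big(\mathfrak p\,(f')^2+k_6f^2-2g^{(6)}f\big)'=-26\gamma^2s\,(f')^2-2g^{(7)}f .
\]
Integrate from $0$ in either direction. The first term on the right has a favourable sign, so $\sup_{[-8,8]}|f|\lesssim\|g\|_{C^7}$. Hence $\|\varphi\|_{C^6([-8,8])}\lesssim\|g\|_{C^7}$, uniformly in $\vartheta$. For $|s|\ge8$, $\varphi$ solves the homogeneous equation, so that $|\varphi^{(n)}|\lesssim|s|^{-\alpha-n}\|g\|_{C^7}$. The map $g\mapsto\varphi$ is linear, so the same bounds hold for the derivatives in $d$. This proves \eqref{eq:test1} and \eqref{eq:test2}.
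\end{proof}

\end{document}
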